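\documentclass[10pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\gt}{\tilde{g}}
\newcommand{\Rc}{\operatorname{Rc}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Rct}{\widetilde{\Rc}}
\newcommand{\Rmt}{\widetilde{\Rm}}
\newcommand{\nabt}{\widetilde{\nabla}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\dfn}{\doteqdot}

\title[A sharp growth condition for uniqueness]
{A sharp curvature growth condition for the uniqueness of the Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that two Ricci flows with the same complete initial metric coincide if their curvatures are bounded by a nondecreasing function $K$ of the distance with $\int^\infty K^{-1/2}\,dr=\infty$. No hypothesis on volume, injectivity radius, or uniform equivalence is needed, the bound may blow up at $t=0$, and for one of the flows only the Ricci tensor need satisfy it. In every dimension $n\geq 6$ the condition is also necessary: whenever the integral converges, we construct two distinct complete solutions which obey the bound and have the same initial metric.
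\end{abstract}
\maketitle

Let $(M^n,g_0)$ be a connected, complete Riemannian manifold. We ask how fast the curvature may grow at infinity before the problem
\begin{equation}\label{eq:rf}
 \partial_t g=-2\Rc(g),\qquad g(0)=g_0,
\end{equation}
admits more than one smooth solution. Uniqueness was proven by Hamilton \cite{Hamilton} for compact $M$ and by Chen and Zhu \cite{ChenZhu} for solutions of bounded curvature. Kotschwar extended it to curvature of quadratic growth. Fix $x_0\in M$ and write $r_0\dfn\dist_{g_0}(x_0,\cdot)$.

\begin{theorem}[Kotschwar \cite{KotschwarEnergy}]\label{thm:kotschwar}
Assume that $\operatorname{vol}_{g_0}B_{g_0}(x_0,r)\leq V_0e^{V_0r^2}$ for all $r$. Two solutions $g(t)$, $\gt(t)$ to \eqref{eq:rf} on $M\times[0,T]$ coincide if both are uniformly equivalent to $g_0$ and $|\Rm|_g+|\Rmt|_{\gt}\leq K_0t^{-\delta}(r_0^2+1)$ for some $\delta<1/2$.
\end{theorem}

Subsequent work has mostly concerned spatially uniform bounds. Kotschwar \cite{KotschwarPersistence} allowed $|\Rm|+|\Rct|\leq K_0t^{-\delta}$ with $\delta<1$. Lee and Ma \cite{LeeMa} allowed $|\Rm|+|\Rmt|\leq K_0/t$ for uniformly equivalent solutions, and Lee \cite{Lee} removed the assumption of equivalence. In another direction, no curvature bound on the solutions is needed on surfaces \cite{Topping}, for certain three-dimensional initial data \cite{Chen}, or, by a recent theorem of Huang and Peng \cite{HuangPeng}, for a short time when $g_0$ has Ricci curvature bounded below and positive injectivity radius.

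Our first result removes the hypotheses of volume growth and uniform equivalence from Theorem \ref{thm:kotschwar} and weakens the curvature bound. Let $r$ and $\tilde r$ denote the distances from $x_0$ in $g(t)$ and $\gt(t)$.

\begin{theorem}\label{thm:unique}
Let $\kappa:(0,T]\to(0,\infty)$ be nonincreasing and $\phi:[0,\infty)\to(0,\infty)$ nondecreasing, with
\[
 \int_0^T\kappa(t)\,dt<\infty,\qquad \int_0^\infty\frac{dr}{\phi(r)}=\infty.
\]
If $g(t)$ and $\gt(t)$ are smooth solutions to \eqref{eq:rf} on $M\times[0,T]$ satisfying
\begin{equation}\label{eq:bound}
 |\Rm|_{g(t)}+|\Rct|_{\gt(t)}\leq\kappa(t)^2\,\phi(r+\tilde r)^2
\end{equation}
on $M\times(0,T]$, then $g(t)=\gt(t)$ for all $t\in[0,T]$.
\end{theorem}

This contains Theorem \ref{thm:kotschwar} and the results just quoted from \cite{KotschwarPersistence}, \cite{LeeMa}, and \cite{Lee}. In terms of the initial distance, we obtain the following.

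\begin{corollary}\label{cor:quad}
Suppose $|\Rm|_g+|\Rct|_{\gt}\leq K_0t^{-\delta}(r_0^2+1)$ with $0\leq\delta<2$. Then $g(t)=\gt(t)$ for $t\leq\min\{T,T_0(n,K_0,\delta)\}$. If also $g(t)\geq\gamma^{-1}g_0$ for a constant $\gamma$, then $g(t)=\gt(t)$ on all of $[0,T]$.
\end{corollary}

Our second result is that the condition on $\phi$ cannot be weakened at all.

\begin{theorem}\label{thm:nonunique}
Let $n\geq6$, and let $\phi:[0,\infty)\to(0,\infty)$ be nondecreasing with $\int_0^\infty dr/\phi(r)<\infty$. There are a complete manifold $(M^n,g_0)$ of polynomial volume growth, a time $T>0$, and smooth complete solutions $g(t)$, $\gt(t)$ to \eqref{eq:rf} on $M\times[0,T]$ such that
\[
 |\Rm|_{g(t)}+|\Rmt|_{\gt(t)}\leq\phi\big(\min\{r_0,r,\tilde r\}\big)^2
\]
and $g(t)\neq\gt(t)$ for every $t\in(0,T]$.
\end{theorem}

The two theorems give an analog of T\"acklind's test for the heat equation \cite{Tacklind}.

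\begin{corollary}\label{cor:test}
Let $n\geq6$, and let $K$ be positive and nondecreasing. Complete $n$-dimensional solutions satisfying $|\Rm|\leq K(r)$ are always determined by their initial metrics if and only if $\int^\infty K(r)^{-1/2}\,dr=\infty$.
\end{corollary}

Thus curvature growth of order $r^2(\log r)^{p}$ guarantees uniqueness precisely when $p\leq2$. We do not decide whether the condition is necessary in dimensions $3$, $4$, and $5$. Nor do we decide whether it remains necessary among solutions uniformly equivalent to $g_0$, since our examples are not of this kind.

The proof of Theorem \ref{thm:unique} keeps the principle of \cite{KotschwarEnergy} that the difference of the curvatures satisfies a parabolic equation and the difference of the metrics an ordinary one. We apply it on the local curvature scale and iterate over shrinking balls, a scheme used for other purposes in \cite{Hochard} and \cite{Lee}. The proof of Theorem \ref{thm:nonunique} rests on the instability of the Riemannian Schwarzschild metric \cite{GPY}; its other antecedents are described in Section \ref{ssec:strategy}.

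\section{Preliminaries}

We write $h\dfn g-\gt$ in this section and the next, and take norms and derivatives with respect to $g(t)$ unless otherwise indicated. The Lichnerowicz Laplacian is $\Delta_L$, and $B_\varsigma$ is the ball of radius $\varsigma$ about the origin in $\RR^n$.

\subsection{H\"older norms and standard estimates}
For a tensor field $X$ and $\ell>0$, put
\[
 [X]_{x,\ell}\dfn\sum_{i=0}^2\ell^i|\nabla^iX|(x)
 +\ell^{5/2}\sup_\gamma\frac{|\nabla^2X(x)-\mc{P}_\gamma\nabla^2X(\gamma(1))|}{\operatorname{length}(\gamma)^{1/2}},
\]
where $\gamma$ ranges over the geodesics from $x$ of length at most $\ell$ and $\mc P_\gamma$ is parallel transport. Let $[X]^0_{x,\ell}$ be the corresponding $C^{1/2}$ quantity. Subdividing geodesics gives
\begin{equation}\label{eq:scale}
 [X]_{x,\ell'}\leq C\sup_{x'\in B(x,2\ell)}[X]_{x',\ell}\qquad\text{for }\ell\leq\ell'\leq2\ell.
\end{equation}
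Suppose $\pi:B_4\to M$ is a local diffeomorphism with $\pi(0)=x$, and $\pi^*g$ is within a factor of two of the Euclidean metric and has bounded derivatives. Then
\begin{equation}\label{eq:chart}
 [X]_{x,1}\leq C\|\pi^*X\|_{C^{2,1/2}(B_2)},\qquad
 \|\pi^*X\|_{C^{2,1/2}(B_3)}\leq C\sup_{x'\in B(x,5)}[X]_{x',1}.
\end{equation}
Since $\pi$ need not be injective, the injectivity radius plays no role here.

We will use Shi's local derivative estimates \cite{Shi}, including the version which holds up to $t=0$ when the initial curvature has bounded derivatives \cite[Ch.~3]{MorganTian}, and the following three results.

\smallskip
\noindent(A) \emph{Schauder estimate} (\cite{Brandt}, \cite{DongZhang}). Let $X$ solve a uniformly parabolic system $\partial_tX=a^{ij}\partial_i\partial_jX+b\ast\partial X+c\ast X+E$ on $B_3\times[t-1/8,t]$, with scalar $a^{ij}$ and with coefficients bounded in $C^{1/2}(B_3)$ uniformly in time. Then
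\[
 \|X(t)\|_{C^{2,1/2}(B_2)}\leq C\sup_{t-1/8\leq s\leq t}\big(\|X(s)\|_{L^2(B_3)}+\|E(s)\|_{C^{1/2}(B_3)}\big).
\]

\noindent(B) \emph{Local curvature estimate} (\cite{KMW}). Suppose a Ricci flow satisfies $|\Rc|\leq1$ on $U\times[0,t]$ and $|\Rm|\leq C_0$ on $U\times\{0\}$, where $U=B_{g(0)}(x,1)\Subset M$ and $1/16\leq t\leq2$. Then $|\Rm|(x,t)\leq C(n,C_0)$.

\smallskip
\noindent(C) \emph{Shrinking balls} (\cite[Lemma 3.2]{SimonTopping}). Suppose a Ricci flow satisfies $\Rc\leq g$ on $U\times[0,t]$, where $U=B_{g(0)}(x,R)\Subset M$ and $t\leq1$. Then $B_{g(t)}(x,R-\beta)\subset U$, where $\beta=\beta(n)$.

\subsection{An evolution inequality and decay at the initial time}

\begin{lemma}\label{lem:basic}
Let $g$ and $\gt$ be Ricci flows on $B_3\times[a,t]$, uniformly equivalent to the Euclidean metric, with $g$, $\gt$, and $\Rct$ bounded in $C^{2,1/2}(B_3)$. If $t\geq a+1/8$ or $h(a)=0$, then
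\[
 \|\partial_th(t)\|_{C^{2,1/2}(B_2)}\leq C\sup_{a\leq s\leq t}\|h(s)\|_{C^{2,1/2}(B_3)},
\]
where $C$ depends only on $n$ and the assumed bounds.
\end{lemma}
\begin{proof}
We have $\partial_th=-2S$, where $S\dfn\Rc-\Rct$ satisfies
\[
 \partial_tS=\Delta_LS+E,\qquad E\dfn(\Delta_L-\widetilde\Delta_L)\Rct.
\]
The coefficients of $\Delta_L$ are smooth functions of the $2$-jet of $g$. Hence $\|S\|_{C^0}+\|E\|_{C^{1/2}}\leq C\|h\|_{C^{2,1/2}}$, and (A) applies. If $h(a)=0$, we first extend $S$ and $E$ by zero, and the coefficients as constants in time, to times before $a$.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $g$ and $\gt$ be smooth Ricci flows with $g(0)=\gt(0)$. For each compact $\Omega$ there are $c,C>0$ such that $\|h(t)\|_{C^{2,1/2}(\Omega)}\leq Ce^{-c/t}$.
\end{lemma}
\begin{proof}
It suffices to consider $\Omega=\overline{B_1}$ in a chart containing $\overline{B_2}$. For small $\ell$, let $\mc F(\varsigma,t)$ be the supremum, over $|x|\leq\varsigma$ and $s\leq t$, of the $C^{2,1/2}(B_2)$ norms of the functions $h_{ij}(x+\ell\,\cdot\,,s)$. After parabolic rescaling, Lemma \ref{lem:basic} gives
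\[
 \mc F(\varsigma,t)\leq C\ell^{-2}\int_0^t\mc F(\varsigma+3\ell,s)\,ds
\]
for $\varsigma\leq3/2$, with $C$ independent of $\ell$. Iterating $m=\lfloor1/(10\ell)\rfloor$ times (as in the Lieb--Robinson bound \cite{LiebRobinson}), we find that
\[
 \mc F(1,t)\leq C\,\frac{(Ct\ell^{-2})^m}{m!}\leq C\Big(\frac{C_1t}{\ell}\Big)^m.
\]
For small $t$, take $\ell=eC_1t$. The factor $\ell^{-5/2}$ incurred in returning to the unscaled norm is absorbed by reducing $c$.
\end{proof}

\section{The case of a divergent integral}

In this section, $C$ depends only on $n$.

\subsection{A single time-step}

\begin{lemma}\label{lem:step}
There are $\epsilon_0,L_0>0$, depending only on $n$, with the following property. Let $g$ and $\gt$ be Ricci flows on $M\times[-1,b]$, where $0<b\leq1$. Let $d\dfn\dist_{g(0)}(x_0,\cdot)$, and suppose $U=\{d<R\}\Subset M$. If $|\Rm|+|\Rct|_{\gt}\leq\epsilon_0$ on $U\times[-1,b]$ and
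\[
 [h(t)]_{x,1}\leq\epsilon_0e^{d(x)-R}\qquad\text{on }U\times[-1/4,0],
\]
then $[h(t)]_{x,1}\leq\epsilon_0e^{d(x)-R+L_0}$ whenever $d(x)\leq R-L_0$ and $t\in[0,b]$.
\end{lemma}
\begin{proof}
Take $\epsilon_0$ small. At $t=-1/4$ the metrics are $C^2$-close on $U$, so $|\Rmt|\leq C$ there. By (B) and Shi's estimates, both curvature tensors, and their covariant derivatives of order at most five, are bounded on $\{d\leq R-20\}\times[-1/8,b]$.

For $d(x)\leq R-30$, pull back both solutions to $B_4$ by the exponential map of $g(0)$ at $x$. Then $g(t)$ is bounded in $C^4$ and satisfies the conditions for \eqref{eq:chart}. By hypothesis, $\gt(-1/8)$ is bounded in $C^{2,1/2}(B_3)$. Integrating
\[
 \partial_t\widetilde\Gamma=\gt^{-1}\ast\nabt\Rct,\qquad
 \partial_t\partial\widetilde\Gamma=\gt^{-1}\ast(\nabt^2\Rct+\widetilde\Gamma\ast\nabt\Rct),
\]
we see that $\widetilde\Gamma$ remains bounded in $C^1$. The right sides are then uniformly Lipschitz, so $\widetilde\Gamma$ remains bounded in $C^{1,1/2}$. Hence $\gt$ and $\Rct$ are bounded in $C^{2,1/2}(B_3)$ on $[-1/8,b]$. In particular, $[h(t)]_{x,1}\leq C$, and Lemma \ref{lem:basic} applies for $t\in[0,b]$ with $a=-1/8$.

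Define
\[
 \mc F(t)\dfn\sup\big\{e^{R-d(x)}[h(s)]_{x,1}\;:\;d(x)\leq R-30,\ -1/8\leq s\leq t\big\}.
\]
Points with $d(x)\geq R-40$ contribute at most $C$. At the other points we integrate Lemma \ref{lem:basic} from time $0$ and use \eqref{eq:chart}. This gives $\mc F(t)\leq C+C\int_0^t\mc F$, and so $\mc F(b)\leq C$. Take $L_0\geq30$ with $\epsilon_0e^{L_0}\geq C$.
\end{proof}

\subsection{A local estimate}
The next result does not require completeness.

\begin{proposition}\label{prop:local}
There is $L_2=L_2(n)$ with the following property. Let $g$ and $\gt$ solve \eqref{eq:rf} on $M\times[0,T]$. Suppose $B_{g_0}(x_0,2R)\Subset M$ and \eqref{eq:bound} holds on this ball, with $\kappa$ nonincreasing and $\phi\geq1$ nondecreasing. If $L_2\sqrt T\leq R'\leq R$ and
\begin{equation}\label{eq:room}
 \int_{R'}^R\frac{dr}{\phi(8r)}\geq L_2\Big(\sqrt T+\int_0^T\kappa\,dt\Big),
\end{equation}
then $|h|+\sqrt T\,|\nabla h|+T|\nabla^2h|\leq e^{-R'/\sqrt T}$ on $\{x_0\}\times[0,T]$.
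\end{proposition}
\begin{proof}
Put $\bar\kappa(t)\dfn\epsilon_0^{-1/2}\kappa(t/2)+2t^{-1/2}$. Let $L_1=L_1(n)$ be a large constant, and take $L_2$ much larger. Starting from a small $t_0>0$ and $R_0=R$, define
\begin{gather*}
 \ell_j^*\dfn\frac1{\bar\kappa(t_j)\phi(4R_j)},\qquad \ell_0\dfn\ell_0^*,\qquad \ell_j\dfn\min\{2\ell_{j-1},\ell_j^*\},\\
 t_{j+1}\dfn\min\{t_j+\ell_j^2,T\},\qquad R_{j+1}\dfn R_j-L_1\ell_j.
\end{gather*}
The $\ell_j$ are nondecreasing and $\ell_j^2\leq t_j/4$. We stop when $t_j$ reaches $T$.

We first check that $R_j\geq R'$ throughout. While this holds, $R_{j+1}\geq R_j/2$, so
\[
 \int_{R_{j+1}}^{R_j}\frac{dr}{\phi(8r)}\leq\frac{L_1\ell_j}{\phi(4R_j)}.
\]
If $\ell_j=\ell_j^*$, the right side equals $L_1\ell_j^2\bar\kappa(t_j)\leq L_1\int_{t_j}^{t_j+\ell_j^2}\bar\kappa(t/2)\,dt$. The remaining $\ell_j$ each double their predecessor, so their sum is at most $\sqrt T$. The total is therefore at most $CL_1(\sqrt T+\int_0^T\kappa)$, and the claim follows from \eqref{eq:room}.

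Let $d_j\dfn\dist_{g(t_j)}(x_0,\cdot)$ and $U_j\dfn\{d_j<R_j\}$. We prove by induction that $U_j\subset B_{g_0}(x_0,3R/2)$ and
\begin{equation}\label{eq:induct}
 [h(t)]_{x,\ell_j}\leq\epsilon_0\exp\Big(\frac{d_j(x)-R_j}{\ell_j}\Big)\qquad\text{on }U_j\times[t_j-\ell_j^2/4,\,t_j].
\end{equation}
Since $\bar\kappa$ is monotone and integrable, $R/\ell_0=o(1/t_0)$ as $t_0\to0$. The case $j=0$ thus follows from Lemma \ref{lem:decay} for all sufficiently small $t_0$.

Assume the claim for $j$, and let $t\in[t_j-\ell_j^2,t_{j+1}]$. As long as $g(t)$ and $\gt(t)$ are at most $4g(t_j)$ on $U_j$, we have $r+\tilde r\leq4R_j$ there, and hence $|\Rm|+|\Rct|_{\gt}\leq\epsilon_0\ell_j^{-2}$. Since $\epsilon_0$ is small, a continuity argument from $t_j$ in both directions shows that these bounds hold on the whole interval. After rescaling, Lemma \ref{lem:step} yields
\begin{equation}\label{eq:after}
 [h(t)]_{x,\ell_j}\leq\epsilon_0\exp\Big(\frac{d_j(x)-R_j}{\ell_j}+L_0\Big)
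\end{equation}
for $d_j(x)\leq R_j-L_0\ell_j$ and $t\in[t_j,t_{j+1}]$. By (C), $d_j\leq d_{j+1}+\beta\ell_j$ on $U_{j+1}$, so $U_{j+1}\subset U_j$. For $L_1$ large, \eqref{eq:scale} and \eqref{eq:after} give
\[
 [h(t)]_{x,\ell_{j+1}}\leq\epsilon_0\exp\Big(\frac{d_{j+1}(x)-R_{j+1}}{\ell_j}\Big)\qquad\text{on }U_{j+1}\times[t_j,t_{j+1}].
\]
If $t_{j+1}<T$, this implies \eqref{eq:induct} for $j+1$, because $\ell_j\leq\ell_{j+1}\leq2\ell_j$.

At $x_0$, \eqref{eq:after} gives $[h(t)]_{x_0,\ell_j}\leq e^{-R'/\ell_j}$. Since $\ell_j\leq\sqrt T$ and $R'\geq2\sqrt T$, we have $T\ell_j^{-2}e^{-R'/\ell_j}\leq e^{-R'/\sqrt T}$. This proves the estimate for $t\geq t_0$, and $t_0$ was arbitrarily small.
\end{proof}

Taking $\kappa$ and $\phi$ constant and $R'=R/2$, we obtain a special case for later use.

\begin{corollary}\label{cor:local}
Suppose two Ricci flows agree at $t=0$ and have curvature bounded by $P\geq1$ on $B_{g_0}(x,2R)\times[0,T]$, where the ball is relatively compact and $T\leq1$. If $R\geq C\sqrt P$, then $|h|+|\nabla h|+|\nabla^2h|\leq e^{-R/2}$ on $\{x\}\times[0,T]$.
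\end{corollary}

\subsection{Vanishing of $h$}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
Moving a constant into $\kappa$, we may assume $\phi\geq1$. For any $R'$, condition \eqref{eq:room} holds when $R$ is large. Letting $R'\to\infty$ gives $h(x_0,t)=0$. A change of base point alters $r$ and $\tilde r$ by a bounded amount, so the hypotheses hold at every base point, with a translate of $\phi$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quad}]
Fix $x$ and let $R$ be large. On $B_{g_0}(x,2R)$ the bound \eqref{eq:bound} holds with $\phi\equiv4R$ and $\kappa=\sqrt{K_0}\,t^{-\delta/2}$. With $R'=R/2$, the left side of \eqref{eq:room} is $1/8$, so \eqref{eq:room} holds on a time interval depending only on $n$, $K_0$, and $\delta$. Now let $R\to\infty$. If $g(t)\geq\gamma^{-1}g_0$, then $r_0\leq\sqrt\gamma\,r$, and Theorem \ref{thm:unique} applies.
\end{proof}

\section{The case of a convergent integral}

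We now construct the first of the two solutions in Theorem \ref{thm:nonunique}. It suffices to treat $n=6$ and then take products with $\RR^{n-6}$.

\subsection{A remark on the strategy}\label{ssec:strategy}
The solution is a warped product over a surface, and its fiber is a linearly unstable Ricci-flat manifold. Where the fiber is small, perturbations grow quickly, as in the Gregory--Laflamme instability \cite{GL}, \cite{Gregory}. At distance $2^k$ from the origin we attach a long, thin, capped cylinder, near whose tip the fiber has curvature of order $K_k$. The cylinder retracts under the flow, and the small fibers disappear at a prescribed time $t_k$. (Thin cylinders were also used to delay an event in \cite{GiesenTopping}.)

A perturbation leaving the $(k+1)$-st cylinder at time $t_{k+1}$ has time $\delta_k=t_k-t_{k+1}$ to reach the $k$-th and grow there. The exponential gain $K_k\delta_k$ dominates the Gaussian loss $4^k/\delta_k$ once $\delta_k$ is a large multiple of $2^kK_k^{-1/2}$. These times are summable when the integral converges, and so a perturbation can arrive from infinity at $t=0$. The passage from linear growth to nonuniqueness is modeled on unstable-manifold arguments in fluid mechanics \cite{JiaSverak}, \cite{ABC}.

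\subsection{The fiber and the parameters}
Let $Z=\RR^2\times S^2$ carry the Riemannian Schwarzschild metric
\[
 g_Z=(1-w^{-1})\,d\theta^2+(1-w^{-1})^{-1}dw^2+w^2g_{S^2},\qquad w\geq1,\quad\theta\in\RR/4\pi\mathbb Z.
\]
It is complete and Ricci-flat, has bounded geometry, and its curvature tends to zero at infinity. We write $\Delta_L=\Delta+2\mathring R$ on $Z$. The following fact goes back to \cite{GPY}.

\begin{lemma}\label{lem:fiber}
The top $\lambda$ of the $L^2$ spectrum of $\Delta_L$ on symmetric two-tensors on $Z$ is a positive eigenvalue. A corresponding eigentensor $\xi$ is trace-free, is divergence-free, and decays exponentially.
\end{lemma}
\begin{proof}
The sectional curvatures are $w^{-3}$ along the two factors and $-w^{-3}/2$ on mixed coordinate planes. For $X=\psi(w)(g_Z-2w^2g_{S^2})$, the integral of $2\langle\mathring RX,X\rangle-|\nabla X|^2$ is therefore a positive multiple of
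\[
 \int_1^\infty\big(4(2w^{-1}-1)\psi^2-w(w-1)(\psi')^2\big)\,dw.
\]
This equals $1/3$ for $\psi=w^{-2}$, so $\lambda>0$. The essential spectrum lies in $(-\infty,0]$, since the curvature decays. Hence $\lambda$ is an eigenvalue and $\xi$ decays exponentially. The trace and divergence of $\xi$ are $L^2$ solutions of $\Delta Y=\lambda Y$, and so vanish.
\end{proof}

From now on, $\eta>0$ is a small absolute constant, and $k_0$ is an integer taken large in terms of $\eta$ and $\phi$. The constants $C$ and $c$ are independent of $\eta$, $\phi$, and $k_0$, while $C'$ may depend on them. Set
\[
 a_k\dfn\sum_{j\geq0}2^{-|k-j|/10}\frac{2^j}{\phi(2^j)},\qquad K_k\dfn\frac{4^k}{a_k^2},\qquad
 \delta_k\dfn\frac{a_k}{\eta^{2}},\qquad t_k\dfn\sum_{j\geq k}\delta_j.
\]
The hypothesis on $\phi$ gives $\sum a_k<\infty$, and $2^{-1/10}\leq a_{k+1}/a_k\leq2^{1/10}$. Thus $K_k$ is increasing and, for $k\geq k_0-1$,
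\begin{equation}\label{eq:params}
 2^{-k/9}\leq a_k\leq1,\qquad4^k\leq K_k\leq\min\{8^k,\phi(2^k)^2\},\qquad t_k\leq1.
\end{equation}

\subsection{A model solution}
A warped product $g_N+e^{2u}g_F$ over a surface $N$, with a Ricci-flat four-dimensional fiber, solves the Ricci flow if and only if
\begin{equation}\label{eq:warped}
 \partial_tg_N=-\scal(g_N)\,g_N+8\nabla^2u+8\,du\otimes du,\qquad\partial_tu=\Delta_Nu+4|\nabla u|^2.
\end{equation}
This system does not involve $F$, so we may solve it with $F=\RR^4$.

We write rotationally symmetric metrics on $\RR^2$ as
\[
 ds^2+b^2d\tau^2=\Theta^{-1}dy^2+\Theta\,d\tau^2,\qquad\tau\in\RR/2\pi\mathbb Z,
\]
where $s$ is the distance from the center and $2\pi y$ is the enclosed area. Primes denote $y$-derivatives. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $(-\infty,1/2]$ and $\chi=0$ on $[1,\infty)$. For $k\geq k_0$, let $P=P_k\dfn2^{k/2}$ and define $\Theta_0$ by
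\[
 \Theta_0(0)=0,\qquad\Theta_0'(y)=2\chi(Py)+2\chi(P(8-y)).
\]
This describes a capped cylinder of radius about $P^{-1/2}$. Its complement $\{y\geq8\}$ is the exterior of a Euclidean disk of radius at most $2P^{-1/2}$. Choose a nondecreasing function $v_k$ with
\[
 v_k=-\tfrac12\log K_k\ \text{ on }[0,2t_k-\eta\delta_k],\qquad v_k=0\ \text{ on }[2t_k,\infty),\qquad|v_k^{(i)}|\leq C_i\,k\,2^{ik/9}.
\]
The metric $\Theta_0^{-1}dy^2+\Theta_0d\tau^2+e^{2v_k(y)}g_{\RR^4}$ is complete and satisfies $|\nabla^i\Rm|\leq C_iP^{1+i/2}$. Let $g_k(t)$ be its maximal Ricci flow of bounded curvature. By uniqueness, $g_k(t)$ has the same symmetries.

\begin{lemma}\label{lem:model}
The solution $g_k(t)$ exists on $[0,1]$ and satisfies the following.
\begin{enumerate}
\item[(a)] $|\Rm|\leq CP$, $|\nabla u|\leq1$, and the injectivity radius of the base is at least $cP^{-1/2}$.
\item[(b)] $|u-v_k(y+2t)|\leq\eta$.
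\item[(c)] $y\leq s^2/2$ and, at each fixed point of $\RR^2$, $|\partial_ts|\leq C(\sqrt P+s)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We work at first on the part of $[0,1]$ where the solution exists. Since $u$ solves the heat equation on the total space, $|\nabla u|^2$ is a subsolution, and so $|\nabla u|\leq1$.

Up to the radial diffeomorphisms generated by $4\nabla u$, the system \eqref{eq:warped} reads $\partial_tg_N=-\scal(g_N)g_N+8\,du\otimes du$, $\partial_tu=\Delta_Nu$. Here $\scal(g_N)=-\Theta''$ and $\Delta_Nu=(\Theta u')'$. In this gauge a fixed point has $\partial_ty=\Theta'-2+J$, where
\[
 J\dfn4\int_0^y\Theta(u')^2\,dy.
\]
As functions of $(y,t)$, therefore, $\Theta$ and $u$ satisfy
\begin{equation}\label{eq:area}
 \partial_t\Theta=\Theta\Theta''+(2-J-\Theta')\Theta',\qquad\partial_tu=\Theta u''+(2-J)u'.
\end{equation}
With $q\dfn(2-\Theta')/\Theta$, differentiation gives
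\begin{align*}
 \partial_t\Theta'&=\Theta\Theta'''+(2-J-\Theta')\Theta''-J'\Theta',\\
 \partial_tu'&=\Theta u'''+(2-J+\Theta')u''-J'u',\\
 \partial_tq&=\Theta q''+(2-J+\Theta')q'+4(u')^2\Theta'.
\end{align*}
On compact time intervals, these unknowns grow at most polynomially in $y$ and the coefficients at most linearly. At $y=0$ we have $\Theta=0$ and $\Theta'=2$, and the first-order coefficients in the equations for $u$, $u'$, and $q$ are positive. The maximum principle thus applies. Writing $m_i\dfn\sup|v_k^{(i)}|$ and noting that $q\leq2P$ initially, we obtain
\begin{equation}\label{eq:mp}
 0\leq\Theta'\leq2,\qquad0\leq u'\leq m_1,\qquad0\leq q\leq2P+8m_1^2\leq3P.
\end{equation}
In particular, $\Theta\leq2y$, and so $y\leq s^2/2$.

Since $b_s=\Theta'/2=1-qb^2/2$, \eqref{eq:mp} gives $\max\{0,1-2Pb^2\}\leq b_s\leq1$. Hence $b\geq c\min\{s,P^{-1/2}\}$. It follows that, at each time and for small $\nu$, every ball of radius $\nu P^{-1/2}$ is $(1+C\sqrt\nu)$-bi-Lipschitz to a Euclidean domain. (Freeze $u$ at the center. Use polar coordinates if the center has $s\leq\sqrt\nu P^{-1/2}$, and freeze $b$ as well otherwise.) Also, $\scal\geq-CP$ by the maximum principle.

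We now use the pseudolocality theorem \cite{Perelman}, \cite{CTY}. For a complete flow of bounded curvature, it says that if at some time a ball of radius $\varsigma$ has $\scal\geq-\varsigma^{-2}$ and an almost Euclidean isoperimetric constant, then $|\Rm|\leq t^{-1}+C\varsigma^{-2}$ at its center after any time $t\leq c\varsigma^2$ has elapsed. Fix $\nu$ small and apply this from every starting time. Together with the doubling-time estimate near $t=0$, it gives $|\Rm|\leq CP$. The solution therefore exists on $[0,1]$, and (a) follows.

The function $\bar\Theta\dfn2P^{-1}(1+e^{P(y+5t-7)})$ satisfies
\[
 \partial_t\bar\Theta>\bar\Theta\bar\Theta''+(2-\bar\Theta')\bar\Theta',
\]
and exceeds $\Theta$ at $t=0$, at $y=0$, and for large $y$. As $J\Theta'\geq0$, we have $\Theta\leq\bar\Theta$. Thus $\Theta\leq4/P$ and $J\leq32m_1^2/P$ for $y\leq2$. The derivatives of $v_k(y+2t)$ are supported in this region, so $v_k(y+2t)$ satisfies the second equation of \eqref{eq:area} up to an error of at most $(4m_2+32m_1^3)/P$. This tends to zero as $k\to\infty$, and the maximum principle gives (b).

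Finally, $\partial_ts=-\int_0^s\Rc(\partial_s,\partial_s)$. The part of the integral over $s\leq P^{-1/2}$ is $O(\sqrt P)$. The rest equals
\[
 \Big[\frac{b_s}b+4u_s\Big]_{P^{-1/2}}^s+\int_{P^{-1/2}}^s\Big(\frac{b_s^2}{b^2}+4u_s^2\Big)ds,
\]
which is $O(\sqrt P+s)$ because $b_s^2\leq b_s$. This proves (c).
\end{proof}

\subsection{The background solution}
Form a surface $N$ from the Euclidean plane by replacing a small disk about each point $p_k=(2^k,0)$, $k\geq k_0$, with the region $\{y\leq8\}$ of the $k$-th initial model. Let $u=v_k$ on these regions and $u=0$ elsewhere. Write $o_k$ for the $k$-th tip. Let $D_k$ and $N_k$ be the compact parts of $N$ enclosed by the circles $|x-p_k|=2^k/10$ and $|x|=3\cdot2^{k-1}$, respectively. Choose a smooth function $\rho$ which is constant on each $D_k$, is comparable to $2^{k_0}+|x|$, and has first and second derivatives bounded by $C$.

\begin{proposition}\label{prop:background}
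These data have a smooth solution $(g_N,u)$ of \eqref{eq:warped} on $N\times[0,1]$ with the following properties.
\begin{enumerate}
\item[(a)] The curvature of $g_N+e^{2u}g_{\RR^4}$ is at most $C\rho^{1/2}$, and $|\nabla u|+|\nabla\rho|+|\nabla^2\rho|\leq C$. The injectivity radius of $g_N$ is at least $c\rho^{-1/4}$, and $\{\rho\leq R\}$ has area at most $CR^2$.
\item[(b)] Everywhere $e^{2u}\leq2$. We have $e^{-2u}\leq2$ outside $\bigcup D_k$, and also on $D_k$ when $t\geq t_k$. On $D_k$, $e^{-2u}\leq(1+C\eta)K_k$ at all times. For $t\leq t_k-\eta\delta_k$, $e^{-2u}\geq(1-C\eta)K_k$ within distance $\frac12\sqrt{\eta\delta_k}$ of $o_k$.
\item[(c)] Any two points of $\bigcup_{i\leq k}D_i$ can be joined, during any time interval $[t,t']\subset[0,1]$, by a curve in $N_k$ which stays at distance at least one from $\partial N_k$ and has speed at most $C2^k/(t'-t)$.
\end{enumerate}
\end{proposition}
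\begin{proof}
First attach only the cylinders with $k\leq j$, and consider the bounded-curvature Ricci flow with fiber $\RR^4$. It remains a warped product by uniqueness. Initially $|\Rm|\leq C\rho^{1/2}$. Suppose that $|\Rm|\leq\rho$ on $[0,t]$, where $t\leq1$.

For a point over $D_k$, the initial ball of radius $c\rho$ is isometric to a ball in the $k$-th model. For a point over the complement of $\bigcup D_k$, it is Euclidean. Since $c\rho\gg\sqrt\rho$, Corollary \ref{cor:local} shows that the solution differs from $g_k$, or from the flat metric, by at most $e^{-c\rho}$ in $C^2$ at that point.

Lemma \ref{lem:model} now improves the curvature bound to $C\rho^{1/2}\leq\rho/2$, and also bounds the curvature by $CP_j$. As $\rho$ is proper, a continuity argument shows that the solution exists on $[0,1]$ with these estimates. By Shi's estimates, a subsequence converges locally smoothly as $j\to\infty$, and the limit satisfies the same comparisons.

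Properties (a) and (b) follow from these comparisons and Lemma \ref{lem:model}. For the area bound, note that Lemma \ref{lem:model}(c) gives $s\leq C2^k$ on $D_k$. For (c), use curves of Euclidean length at most $C2^k$ outside the $D_i$. Inside $D_i$, use radial curves along which $s$ is linear in time; their speed is controlled by Lemma \ref{lem:model}(c).
\end{proof}

Our first solution is
\[
 g(t)\dfn g_N(t)+e^{2u}g_Z\qquad\text{on }M\dfn N\times Z,\quad0\leq t\leq T\dfn t_{k_0-1}.
\]
It is complete, and $g_0\dfn g(0)$ has polynomial volume growth. Its curvature tensor is that of the flat-fiber metric plus the intrinsic curvature of the fiber. Hence
\begin{equation}\label{eq:curv}
 |\Rc|\leq C\rho^{1/2},\qquad|\Rm|\leq C(\rho^{1/2}+e^{-2u})\leq C\rho^3.
\end{equation}
By Proposition \ref{prop:background} and Shi's estimates, $g$ has uniformly bounded geometry on the parabolic scale $\rho^{-2}$, and $g_N$ on the scale $\rho^{-1/4}$.

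\section{A second solution with the same initial metric}

For $k\geq k_0-1$, let $I_k\dfn(t_{k+1},t_k]$ and $\sigma_k\dfn\lambda K_k\delta_k$. Define
\[
 \Lambda(t)\dfn\lambda K_k\ \text{ for }t\in I_k,\qquad\Sigma(t)\dfn\int_t^T\Lambda(t')\,dt'.
\]
Since $3\leq\sigma_{k+1}/\sigma_k\leq5$, for $t\in I_k$ and $k\geq k_0$ we have
\begin{equation}\label{eq:sigma}
 \Sigma(t)\geq\sigma_{k-1}\geq4^{k-1},\qquad\sum_{i=k_0}^k\sigma_i\leq8\Sigma(t).
\end{equation}
In particular, $\Sigma(t)\to\infty$ as $t\searrow0$.

\subsection{A solution of the linearized equation}
For a function $f$ on $N\times(0,T]$, put $h_1\dfn fe^{2u}\xi$. Because $\xi$ is trace-free and divergence-free on $Z$, the same is true of $h_1$ on $M$, and the warped product formulas give
\[
 (\partial_t-\Delta_L)h_1=\big(\partial_tf-\Delta_gf-\lambda e^{-2u}f\big)e^{2u}\xi.
\]
(The terms $\mp2|\nabla u|^2h_1$ coming from $\Delta$ and $2\mathring R$ cancel, and the Ricci terms account for $\partial_te^{2u}$.) We therefore consider the scalar equation
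\begin{equation}\label{eq:scalar}
 \partial_tf=\Delta_Nf+4\langle\nabla u,\nabla f\rangle+Vf,\qquad V\dfn\lambda e^{-2u}.
\end{equation}
Let $\ell_k\dfn\eta^{-1}K_k^{-1/2}=2^{-k}\eta\delta_k$.

\begin{lemma}\label{lem:relay}
Let $k\geq k_0$, $t\in[t_{k+1},t_k]$, and $x\in\bigcup_{i\leq k}D_i$. Let $f\geq0$ solve \eqref{eq:scalar} on $N_k\times[t,T]$. Then
\[
 \inf_{B_{g_N(t)}(x,\ell_k)}f(\cdot,t)\leq C'e^{-\frac9{10}\Sigma(t)}f(o_{k_0},T).
\]
If $f$ is a nonnegative solution on $N_k\times[t-\ell_k^2,T]$, the same bound holds for $f(x,t)$.
\end{lemma}
\begin{proof}
Using Proposition \ref{prop:background}(c), construct a curve $\gamma:[t,T]\to N_k$ as follows. It travels from $x$ to $o_k$ in time $\eta\delta_k$. For $i=k,k-1,\dots,k_0+1$, it waits at $o_i$ until time $t_i+\eta\delta_i$, and then travels to $o_{i-1}$ in time $\eta\delta_{i-1}$. Thereafter it stays at $o_{k_0}$.

During $I_i$ the speed of $\gamma$ is at most $C/\ell_i$. By Proposition \ref{prop:background}(b), for $k_0\leq i\leq k$ we have $V\geq(1-C\eta)\Lambda$ within distance $C\ell_i$ of $\gamma$ at all times in $I_i\cap[t,T]$ outside a set of measure $C\eta\delta_i$.

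Divide $[t,T]$ into steps, those meeting $I_i$ having length comparable to $\ell_i^2$, and follow the infimum of $f$ over the ball of radius $\ell_i$ about $\gamma$. On a given step, let $V_0\geq0$ be the function of time given by the infimum of $V$ over a ball of radius $C\ell_i$ which contains all of these balls well inside it. Then $f\exp(-\int V_0)$ is a supersolution of \eqref{eq:scalar} without the potential. The geometry of $N$ is uniformly bounded on this scale. Comparison with the Dirichlet solution on the larger ball thus shows that the step multiplies the infimum by at least $c\exp(\int V_0)$.

At most $C\delta_i\ell_i^{-2}\leq C\eta^2\sigma_i$ steps meet $I_i$. The logarithm of the total factor is therefore at least
\[
 \Sigma(t)-C\eta\sum_{i=k_0}^k\sigma_i-C',
\]
where $C'$ accounts for the last interval $I_{k_0-1}$. For small $\eta$, \eqref{eq:sigma} gives the first assertion.

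For the second, replace the first step by the parabolic Harnack inequality. Its constant depends only on $\eta$, since $\ell_k^2V\leq C\eta^{-2}$ on $N_k$.
\end{proof}

\begin{proposition}\label{prop:null}
Equation \eqref{eq:scalar} has a solution on $N\times(0,T]$ with $f(o_{k_0},T)=1$ and
\begin{equation}\label{eq:null}
 0\leq f\leq C'e^{-2\rho-\frac45\Sigma}.
\end{equation}
\end{proposition}
\begin{proof}
Let $f_j$ solve \eqref{eq:scalar} on $N_j\times[t_{j+1},T]$ with zero boundary values. For initial data, take a smooth function supported in $D_j$, with values in $[0,\mu_j]$, and equal to $\mu_j$ on the ball of radius $\ell_j$ about $o_j$. Choose $\mu_j>0$ so that $f_j(o_{k_0},T)=1$.

Lemma \ref{lem:relay} gives $\mu_j\leq C'e^{-\frac9{10}\Sigma(t_{j+1})}$, and the maximum principle gives $f_j\leq C'\mu_j$ until time $t_{j+1}+\ell_j^2$. After that time the second part of the lemma applies. Thus
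\[
 f_j\leq C'e^{-\frac9{10}\Sigma}\qquad\text{on }\Big(\bigcup_{i\leq k}D_i\Big)\times I_k,\quad k_0\leq k\leq j.
\]
On these sets $2\rho\leq C2^k\leq\Sigma/10$ by \eqref{eq:sigma}. So $f_j$ satisfies \eqref{eq:null} there and at the initial time, with $C'$ independent of $j$.

Off these sets, $V\leq2\lambda$. There the right side of \eqref{eq:null} is a supersolution of \eqref{eq:scalar}, because $\Lambda\geq\lambda4^{k_0-1}$ is large. By the maximum principle, $f_j$ satisfies \eqref{eq:null} everywhere. A subsequence converges locally smoothly to the required solution.
\end{proof}

\subsection{An energy estimate}
Let $\zeta\dfn\eta^{-1}+w$, so that $\zeta^{-2}\in L^2(Z)$, and define
\[
 \omega\dfn\zeta^2e^{(3/2-t/4)\rho}.
\]
We write $\|\cdot\|$ for the norm of $L^2(d\mu_{g(t)})$. From now on, $h$ denotes a symmetric two-tensor on $M$.

\begin{lemma}\label{lem:energy}
If $\partial_th=\Delta_Lh+E$ on a smooth bounded domain and $h$ vanishes on its boundary, then
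\[
 \frac{d}{dt}\|\omega h\|\leq\frac54\Lambda(t)\|\omega h\|+\|\omega E\|.
\]
\end{lemma}
\begin{proof}
With $X\dfn\omega h$, integration by parts gives
\begin{align*}
 \frac12\frac d{dt}\|X\|^2=\int_M\Big(&2\langle\mathring RX,X\rangle-|\nabla X|^2+\langle\omega E,X\rangle\\
 &+\big(|\nabla\log\omega|^2-\tfrac14\rho-\tfrac12\scal(g)\big)|X|^2\Big)d\mu.
\end{align*}
Along a fiber, $\nabla$ differs from the product connection $\nabla^Z$ by a tensor of size at most $C|\nabla u|\leq C$. Hence
\[
 |\nabla X|^2\geq(1-\eta)|\nabla^ZX|^2-C\eta^{-1}|X|^2.
\]
Up to an error of size $C\rho^{1/2}$, the operator $\mathring R$ is that of the fiber, which acts only on the part of $X$ tangent to the fiber. Integrating over each fiber and using the definition of $\lambda$, we obtain
\[
 \int_M\big(2\langle\mathring RX,X\rangle-|\nabla X|^2\big)d\mu\leq\int_M\big((\lambda+C\eta)e^{-2u}+C\eta^{-1}+C\rho^{1/2}\big)|X|^2d\mu.
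\]
Also, $|\nabla\log\omega|^2\leq C+C\eta e^{-2u}$ and $|\scal(g)|\leq C\rho^{1/2}$. As $\rho\geq c2^{k_0}$, the term $-\rho/4$ absorbs every coefficient which does not contain $e^{-2u}$. Finally, $e^{-2u}\leq(1+C\eta)K_k$ on $M\times I_k$ by Proposition \ref{prop:background}(b). The inequality follows for small $\eta$.
\end{proof}

The constants $\eta$ and $k_0$ are now fixed. Put $\Psi\dfn\zeta^{-2}e^{-\rho-\frac23\Sigma}$. Let $\mc X$ and $\mc Y$ be the Banach spaces of continuous symmetric two-tensors on $M\times(0,T]$ (with two continuous spatial derivatives, in the case of $\mc X$) given by the norms
\[
 \|h\|_{\mc X}\dfn\sup_{p,t}\frac{[h(t)]_{p,\rho^{-2}}}{\Psi(p,t)},\qquad
 \|E\|_{\mc Y}\dfn\sup_{p,t}\frac{[E(t)]^0_{p,\rho^{-2}}}{\rho^4\,\Psi(p,t)^2}.
\]
We extend their elements by zero to $t\leq0$.

The weight $\Psi$ increases with $t$ and varies by a bounded factor on balls of radius $C\rho^{-2}$. Since (A) involves only earlier times, it may be applied with this weight on the scale $\rho^{-2}$. In particular, \eqref{eq:null} and the decay of $\xi$ show that $h_1=fe^{2u}\xi$ belongs to $\mc X$.

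\begin{proposition}\label{prop:inverse}
There is a bounded linear map $\mc G:\mc Y\to\mc X$ with $(\partial_t-\Delta_L)\mc GE=E$.
\end{proposition}
\begin{proof}
Solve $\partial_th=\Delta_Lh+E$ with zero initial and boundary values on each domain of a smooth exhaustion of $M$. On a fixed domain, the coefficient in Lemma \ref{lem:energy} may be replaced by its minimum with a constant, so the inequality can be integrated from $t=0$. This gives
\begin{equation}\label{eq:duhamel}
 e^{\frac54\Sigma(t)}\|\omega h(t)\|\leq\int_0^te^{\frac54\Sigma(t')}\|\omega E(t')\|\,dt'.
\end{equation}
The solution operators are therefore uniformly bounded on the space-time $L^2$ space with weight $\omega e^{5\Sigma/4}$. A subsequence converges in the weak operator topology to a linear solution operator $\mc G$, which also satisfies \eqref{eq:duhamel}.

If $\|E\|_{\mc Y}\leq1$, then $\omega|E|\leq\rho^4\zeta^{-2}e^{-\rho/2-4\Sigma/3}$. By Proposition \ref{prop:background}, the right side of \eqref{eq:duhamel} is then at most $C'$. Applying (A) on the scale $\rho^{-2}$, we conclude that
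\[
 [\mc GE(t)]_{p,\rho^{-2}}\leq C'\big(\rho^6\omega^{-1}e^{-\frac54\Sigma}+\Psi^2\big)\leq C'\Psi.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:nonunique}}
For $\hat g=g+h$, let $W^k\dfn\hat g^{ij}(\hat\Gamma^k_{ij}-\Gamma^k_{ij})$. The Ricci--DeTurck equation $\partial_t\hat g=-2\Rc(\hat g)+\mc L_W\hat g$ takes the form
\begin{equation}\label{eq:deturck}
 \partial_th=\Delta_Lh+Q(h),\qquad Q(h)=h\ast\nabla^2h+\nabla h\ast\nabla h+\Rm\ast h\ast h,
\end{equation}
where the coefficients of the contractions depend smoothly on $h$. Near the origin of $\mc X$, therefore,
\[
 \|Q(h)-Q(\bar h)\|_{\mc Y}\leq C'\big(\|h\|_{\mc X}+\|\bar h\|_{\mc X}\big)\|h-\bar h\|_{\mc X}.
\]
For small $\epsilon>0$, the map $h\mapsto\epsilon h_1+\mc GQ(h)$ is a contraction of the ball of radius $2\epsilon\|h_1\|_{\mc X}$. Its fixed point solves \eqref{eq:deturck} and satisfies $\|h-\epsilon h_1\|_{\mc X}\leq C'\epsilon^2$. Extend $g$ smoothly to negative times as a family of metrics. Then $h$, extended by zero, solves the parabolic system \eqref{eq:deturck} across $t=0$, and so is smooth on $M\times[0,T]$.

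The functions $W\rho$ and $W\log\zeta$ are bounded, and $\rho+\log\zeta$ is proper. Hence $-W$ generates diffeomorphisms $\Phi_t$ of $M$, $0\leq t\leq T$, with $\Phi_0=\operatorname{id}$. The metrics
\[
 \gt(t)\dfn\Phi_t^*\big(g(t)+h(t)\big)
\]
form a smooth complete solution to \eqref{eq:rf}.

The part of $W$ linear in $h$ is $\operatorname{div}h-\frac12\nabla\operatorname{tr}h$, which vanishes for $h_1$. Thus $W=O(\epsilon^2)$ in $C^1$ on compact sets, and
\[
 \gt(T)=g(T)+\epsilon h_1(T)+O(\epsilon^2)
\]
locally uniformly. Since $f(o_{k_0},T)=1$, we have $\gt(T)\neq g(T)$ when $\epsilon$ is small.

The tensors $h$, $\nabla h$, and $\nabla^2h$ are uniformly small, so $|\Rmt|_{\gt}\leq C(1+|\Rm|_g)\circ\Phi_t$. The function $\rho\circ\Phi_t$ differs from $\rho$ by a bounded amount and has bounded $\gt(t)$-gradient. Hence $\rho\leq C'(1+\underline r)$, where $\underline r\dfn\min\{r_0,r,\tilde r\}$. From \eqref{eq:params}, \eqref{eq:curv}, and Proposition \ref{prop:background}(b), we deduce that
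\[
 |\Rm|_g+|\Rmt|_{\gt}\leq C'\phi(C'\underline r+C')^2.
\]
Rescale both solutions parabolically so that distances are multiplied by $\mu$. The bound becomes $\mu^{-2}C'\phi(C'\underline r/\mu+C')^2$. Since $\phi$ is positive and nondecreasing, this is at most $\phi(\underline r)^2$ for large $\mu$.

Finally, suppose $g(t_*)=\gt(t_*)$ for some $t_*\in(0,T)$. On $[t_*,T]$ the function $e^{-2u}$ is bounded, so both curvatures grow at most linearly in the distance. Theorem \ref{thm:unique} then gives $g(T)=\gt(T)$, which is false. Thus the solutions differ at every positive time. \qed

\begin{thebibliography}{99}

\bibitem{ABC} D. Albritton, E. Bru\'e, and M. Colombo, \emph{Non-uniqueness of Leray solutions of the forced Navier--Stokes equations}, Ann. of Math. \textbf{196} (2022).

\bibitem{Brandt} A. Brandt, \emph{Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle}, Israel J. Math. \textbf{7} (1969).

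\bibitem{CTY} A. Chau, L.-F. Tam, and C. Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. \textbf{63} (2011).

\bibitem{Chen} B.-L. Chen, \emph{Strong uniqueness of the Ricci flow}, J. Differential Geom. \textbf{82} (2009).

\bibitem{ChenZhu} B.-L. Chen and X.-P. Zhu, \emph{Uniqueness of the Ricci flow on complete noncompact manifolds}, J. Differential Geom. \textbf{74} (2006).

\bibitem{DongZhang} H. Dong and H. Zhang, \emph{Schauder estimates for higher-order parabolic systems with time irregular coefficients}, arXiv:1307.5013.

\bibitem{GiesenTopping} G. Giesen and P. M. Topping, \emph{Ricci flows with bursts of unbounded curvature}, Comm. Partial Differential Equations \textbf{41} (2016).

\bibitem{Gregory} R. Gregory, \emph{Black string instabilities in anti-de Sitter space}, arXiv:hep-th/0004101.

\bibitem{GL} R. Gregory and R. Laflamme, \emph{Black strings and $p$-branes are unstable}, Phys. Rev. Lett. \textbf{70} (1993).

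\bibitem{GPY} D. J. Gross, M. J. Perry, and L. G. Yaffe, \emph{Instability of flat space at finite temperature}, Phys. Rev. D \textbf{25} (1982).

\bibitem{Hamilton} R. S. Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Hochard} R. Hochard, \emph{Short-time existence of the Ricci flow on complete, non-collapsed $3$-manifolds with Ricci curvature bounded from below}, arXiv:1603.08726.

\bibitem{HuangPeng} S. Huang and Z. Peng, \emph{Pseudolocality and strong uniqueness for complete Ricci flows}, arXiv:2610.18364.

\bibitem{JiaSverak} H. Jia and V. \v Sver\'ak, \emph{Are the incompressible 3d Navier--Stokes equations locally ill-posed in the natural energy space?}, J. Funct. Anal. \textbf{268} (2015).

\bibitem{KotschwarEnergy} B. Kotschwar, \emph{An energy approach to the problem of uniqueness for the Ricci flow}, Comm. Anal. Geom. \textbf{22} (2014); arXiv:1206.3225.

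\bibitem{KotschwarPersistence} B. Kotschwar, \emph{Short-time persistence of bounded curvature under the Ricci flow}, Math. Res. Lett. \textbf{24} (2017); arXiv:1507.08246.

\bibitem{KMW} B. Kotschwar, O. Munteanu, and J. Wang, \emph{A local curvature estimate for the Ricci flow}, J. Funct. Anal. \textbf{271} (2016); arXiv:1512.04501.

\bibitem{Lee} M.-C. Lee, \emph{Uniqueness of Ricci flow with scaling invariant estimates}, arXiv:2503.20292.

\bibitem{LeeMa} M.-C. Lee and J. M. S. Ma, \emph{Uniqueness theorems for non-compact mean curvature flow with possibly unbounded curvatures}, Comm. Anal. Geom. \textbf{29} (2021).

\bibitem{LiebRobinson} E. H. Lieb and D. W. Robinson, \emph{The finite group velocity of quantum spin systems}, Comm. Math. Phys. \textbf{28} (1972).

\bibitem{MorganTian} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Clay Math. Monographs 3, Amer. Math. Soc., 2007.

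\bibitem{Perelman} G. Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{Shi} W.-X. Shi, \emph{Deforming the metric on complete Riemannian manifolds}, J. Differential Geom. \textbf{30} (1989).

\bibitem{SimonTopping} M. Simon and P. M. Topping, \emph{Local control on the geometry in 3D Ricci flow}, J. Differential Geom. \textbf{122} (2022); arXiv:1611.06137.

\bibitem{Tacklind} S. T\"acklind, \emph{Sur les classes quasianalytiques des solutions des \'equations aux d\'eriv\'ees partielles du type parabolique}, Nova Acta Soc. Sci. Upsaliensis \textbf{10} (1936).

\bibitem{Topping} P. M. Topping, \emph{Uniqueness of instantaneously complete Ricci flows}, Geom. Topol. \textbf{19} (2015).

\end{thebibliography}

\end{document}
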